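\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}

\title[Collisions of smooth vortex filament pairs]{Generic and self-similar collisions of smooth vortex filament pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study mirror-symmetric pairs of counter-rotating vortex filaments in the model of Klein, Majda and Damodaran \cite{KMD} and Zakharov \cite{Z1,Z2}. We first prove that collision in finite time is generic: in every Sobolev space $H^m$, $m\geq1$, it occurs for an open and dense set of perturbations of the straight antiparallel pair. We then turn to self-similar solutions, which Banica, Faou and Miot \cite{BFM} obtained for large slopes and with a corner in the profile. We construct analytic profiles for every opening slope. Finally we construct an analytic profile that does not oscillate at infinity, and smooth perturbations of the straight pair that collide according to it.
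\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is concerned with the collision of two antiparallel vortex filaments in a three-dimensional incompressible fluid. Crow \cite{Cr} showed that the straight pair is linearly unstable. The question is whether this instability brings smooth filaments into contact, and what shape they have when they touch.

We begin with the model and with what is known about it. In \cite{KMD,Z1,Z2}, almost parallel filaments are graphs $\sigma\mapsto(\Psi_j(t,\sigma),\sigma)\in\C\times\R$, with circulations $\Gamma_j$ and core parameters $\alpha_j>0$, which move according to
\begin{equation}\label{KMD}
i\partial_t \Psi_j+\alpha_j\Gamma_j \partial_\sigma^2\Psi_j+\sum_{k\neq j} \Gamma_k \frac{\Psi_j-\Psi_k}{|\Psi_j-\Psi_k|^2}=0.
\end{equation}
We take two filaments with $\Gamma_1=-\Gamma_2=1$ and $\alpha_1=\alpha_2=1$. As in \cite{Z1,Z2,BFM,BFM2}, we assume that they are mirror images, $\Psi_1=\psi$ and $\Psi_2=-\overline\psi$. The system becomes
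\begin{equation}\label{eqpsi}
i\partial_t\psi+\partial_\sigma^2\psi-\frac1{2\Re\psi}=0.
\end{equation}
The straight pair is $\psi=1-it/2$, and a collision is a zero of $\Re\psi$. The equation is invariant under the time reversal $\psi(t)\mapsto\overline\psi(-t)$.

For circulations of the same sign there are global existence results by Lions and Majda \cite{LM}, Kenig, Ponce and Vega \cite{KPV}, and Banica and Miot \cite{BM}. The last paper also contains collisions of three or more filaments. For opposite signs, Zakharov \cite{Z1,Z2} proposed a self-similar collapse. Klein, Majda and Damodaran \cite{KMD} gave numerical evidence that such a collapse takes place independently of the initial perturbation. Garc\'ia-Azpeitia \cite{GA} constructed spatially periodic standing waves, which do not collide.

The closest works to ours are those of Banica, Faou and Miot. In \cite[Theorem 3.1]{BFM} they found self-similar solutions $\sqrt t\,u(\sigma/\sqrt t)$ with $u(0)=1$ and $u(x)\sim\alpha|x|$ at infinity, provided that $\Re\alpha$ is large. These profiles have a corner at the origin. They solve \eqref{eqpsi} for $\sigma\neq0$, while on the whole line the corner produces a source $2u'(0^+)\delta_0$. In \cite{BFM2} the same profiles, cut off and corrected by an $H^1$ function, were used to obtain colliding filaments that are parallel at infinity. In both papers the corner is present before the collision. To our knowledge, no smooth solution of \eqref{eqpsi} has been proved to collide, nor has any small perturbation of the straight pair, nor any open set of data.

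In Section \ref{sect-generic} we prove that an open and dense set of $H^m$ perturbations leads to a collision in finite time (Theorem \ref{thm-generic}). Explicit examples are given by arbitrarily small, smooth, compactly supported packets of Crow waves. In Section \ref{sect-selfsim} we remove both the corner and the largeness assumption from the theorem of \cite{BFM}: there are analytic profiles for every value of $\Re\alpha>0$. We also show that under the normalization $u(0)=1$ there is a true threshold in $\Re\alpha$ (Theorem \ref{thm-slopes}). We then construct an analytic profile without oscillations (Theorem \ref{thm-profile}), and we realize Zakharov's scenario from $H^\infty$ perturbations of the straight pair (Theorem \ref{thm-local}).

Two parts of the picture in \cite{KMD} are not settled here. We do not prove that the generic collision is self-similar, and we do not treat non-symmetric pairs or other circulation ratios.

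\section{Generic collisions of antiparallel filament pairs}\label{sect-generic}

In this section primes denote $\partial_\sigma$, dots denote $d/dt$, and $\|\cdot\|$ is the norm of $L^2(\R)$. Setting $\psi=1-it/2+z$ and $z=w+iq$, we write \eqref{eqpsi} as
\begin{equation}\label{eqz}
\partial_tw=-q'',\qquad \partial_tq=w''+\frac{w}{2(1+w)}.
\end{equation}
For an integer $m\geq1$, the phase space is the open set
$$X^m=\{z\in H^m(\R,\C):\ \inf(1+\Re z)>0\}.$$
The nonlinearity is Lipschitz on bounded subsets of $H^m$ on which $1+w$ is bounded away from zero. Hence each $z_0\in X^m$ generates a unique maximal solution $z\in C([0,T),X^m)$, which depends continuously on $z_0$. The time $T=T(z_0)$ does not depend on $m$, and the energy
$$E=\|z'\|^2-\int\Phi(w)\,d\sigma,\qquad \Phi(w)=w-\log(1+w),$$
is conserved. If $1+w\geq\delta>0$ then $\|w/(1+w)\|_{H^1}\leq\delta^{-2}\|w\|_{H^1}$, so Gronwall's lemma gives
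\begin{equation}\label{alternative}
T<\infty\quad\Longrightarrow\quad \inf_{[0,T)\times\R}(1+w)=0.
\end{equation}

We shall also write \eqref{eqz} as $\partial_tz=Lz+N(z)$, with
$$Lz=iz''+\frac i2w,\qquad N(z)=-\frac{iw^2}{2(1+w)}.$$
The Crow modes are the frequencies $0<|k|<1/\sqrt2$. Their growth rate $\omega(k)=(k^2/2-k^4)^{1/2}$ reaches its maximum $1/4$ at $|k|=1/2$. Along the linear flow we have $\partial_t(|\hat w|^2+|\hat q|^2)=\Re(\hat w\overline{\hat q})$. Therefore $e^{tL}$ has norm at most $e^{|t|/4}$ on $L^2$, on $H^m$, and for the Wiener norm
$$\|z\|_A=\frac1{2\pi}\int\big(|\hat w|^2+|\hat q|^2\big)^{1/2}dk.$$

\begin{theorem}\label{thm-generic}
Let $m\geq1$.
\begin{enumerate}
\item[(i)] The set of $z_0\in X^m$ such that $T(z_0)<\infty$ contains an open and dense subset of $X^m$.
\item[(ii)] Whenever $T<\infty$, the filaments collide at time $T$: as $t\to T$, the function $\Re\psi(t)$ converges uniformly to a continuous function that vanishes at some point.
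\item[(iii)] Let $\chi\in C_c^\infty(\R,\R)$, $\chi\not\equiv0$. There are $\eps_0,\ell_0>0$ such that, if $0<\eps\leq\eps_0$ and $\ell\geq \ell_0/\eps$, then $T$ is finite on an $H^1$ neighbourhood of
\begin{equation}\label{packet}
z_0=-4q_0''+iq_0,\qquad q_0(\sigma)=\eps\,\chi(\sigma/\ell)\cos(\sigma/2).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
For $\ell=\ell_0/\eps$ the perturbation \eqref{packet} is $O(\sqrt\eps)$ in every $H^m$.
\end{remark}

\begin{remark}
Statement (i) does not extend to all $z_0\neq0$. Take $z_*\ne0$ small in $H^m$, with frequencies in $\{\omega>1/5\}$ and $k^2\hat q_*=-\omega\hat w_*$. Since $2/5>1/4$, the map
$$z\mapsto e^{tL}z_*-\int_t^\infty e^{(t-s)L}N(z(s))\,ds$$
is a contraction on a small ball for the norm $\sup_{t\geq0}e^{t/5}\|z(t)\|_{H^m}$. Its fixed point is a nonzero solution with $T=\infty$.
\end{remark}

The proof starts from Levine's concavity method \cite{Le}, which was applied to Boussinesq equations in \cite{KL,Sa}. Here the straight pair is unstable and the interaction is not a power. The key point is the identity \eqref{identity} below, which is exactly adapted to the maximal Crow rate.

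\subsection{A collision criterion}

Let $z$ be a solution in $X^1$. We decompose $w(0)=g+W_0'$, with $g\in H^1$ and $W_0\in H^2$ real, and we set $\gamma=\|g\|_{H^1}$. Taking for $g$ the low frequencies of $w(0)$, we can make $\gamma$ as small as we wish. Let
$$W(t)=W_0-\int_0^tq'(s)\,ds,\qquad\text{so that}\quad w=g+W'.$$
We define
$$I=\|W\|^2,\qquad G=\dot I-\frac I2,\qquad Q=G-4E,\qquad J=(1+8|E|+I)^{1/2},$$
as well as
$$D=\Big\|w'+\frac W4\Big\|,\qquad M=\int R(w)\,d\sigma,\qquad R(w)=\int_0^w\frac{s^3}{(1+s)^2}\,ds\geq0.$$
Note that $R(w)\geq cw^4$ for $|w|\leq1/2$, and $R(w)\geq c/(1+w)$ for $-1<w\leq-1/2$.

\begin{prop}\label{criterion}
There is an absolute constant $C_1\geq1$ with the following property. If $\gamma<1/(16C_1)$ and $Q(\tau)>8C_1\gamma J(\tau)$ for some $\tau\in[0,T)$, then $T$ is finite on an $H^1$ neighbourhood of $z(0)$.
\end{prop}

\begin{proof}
We have $\dot I=-2\langle W,q'\rangle=2\langle w-g,q\rangle$. Since $z$ is continuous in $H^1$ and $C^1$ in $H^{-1}$, the function $I$ is $C^2$, and
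$$\ddot I=2\|q'\|^2-2\|w'\|^2+\int\frac{w^2}{1+w}+2\langle g',w'\rangle-\int\frac{gw}{1+w}.$$
Differentiating in $w$ one checks that
$$\frac{w^2}{1+w}=3\Phi(w)-\frac{w^2}2+R(w).$$
Moreover $\int\Phi(w)=\|q'\|^2+\|w'\|^2-E$ and $D^2=\|w'\|^2-\frac12\langle w,w-g\rangle+I/16$. It follows that
\begin{equation}\label{virial}
\ddot I=5\|q'\|^2-\frac I{16}-3E+D^2+M+\rho,
\end{equation}
where
$$\rho=2\langle g',w'\rangle-\frac12\langle g,w\rangle-\int\frac{gw}{1+w}.$$
Using $\|q'+W/4\|^2=\|q'\|^2-\dot I/4+I/16$, we arrive at
\begin{equation}\label{identity}
\dot Q=\frac34Q+5\Big\|q'+\frac W4\Big\|^2+D^2+M+\rho.
\end{equation}

Let us estimate $\rho$ for $\gamma\leq1$. From $\|w\|^2=\langle w,g\rangle-\langle w',W\rangle$ we get
\begin{equation}\label{interp}
\|w\|^2\leq1+2J\|w'\|.
\end{equation}
As $\|w'\|\leq D+J/4$, this yields $\|w\|_{H^1}\leq C(D+J)$. We also have $|w|/(1+w)\leq2|w|+CR(w)$. Hence
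$$|\rho|\leq C\gamma(D+J+M)\leq D^2+C_1\gamma(J+M),$$
and this defines $C_1$. If $\kappa=8C_1\gamma\leq1/2$, we obtain
\begin{equation}\label{absorb}
D^2+M+\rho\geq\frac M2-\frac\kappa8J.
\end{equation}
On the other hand, the definition of $J$ gives
\begin{equation}\label{Jdot}
2J\dot J=\frac I2+4E+Q\leq\frac{J^2}2+Q.
\end{equation}

Assume now that $Q(\tau)>\kappa J(\tau)$ and $T=\infty$. As long as $Q\geq0$ we have $\dot J\leq J/4+Q/2$, and so
$$\frac d{dt}(Q-\kappa J)\geq\Big(\frac34-\frac\kappa2\Big)Q-\frac38\kappa J\geq\frac12(Q-\kappa J).$$
Thus $Q>\kappa J$ on $[\tau,\infty)$, and both $Q$ and $G=Q+4E$ tend to $+\infty$. Since $G=-2\langle W,q'+W/4\rangle$, we have $G^2\leq4I\|q'+W/4\|^2$. For large $t$ we deduce that $I>0$ and, by \eqref{identity} and \eqref{absorb},
$$\dot G\geq\frac58Q+\frac54\frac{G^2}I\geq\frac98\Big(\frac G2+\frac{G^2}I\Big)=\frac98\,G\,\frac{\dot I}I.$$
So $GI^{-9/8}$ is eventually nondecreasing, and $\dot I\geq G\geq cI^{9/8}$. Then $I$ blows up in finite time, a contradiction.

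Finally, when $z(0)$ is perturbed in $H^1$, we keep $W_0$ and add the real part of the perturbation to $g$. The two strict inequalities of the statement persist by continuous dependence.
\end{proof}

\subsection{Packets of Crow waves}

For the data \eqref{packet} we take $g=0$ and $W_0=-4q_0'$. Constants in this subsection may depend on $\chi$.

\begin{proof}[Proof of Theorem \ref{thm-generic} (iii)]
When $g=0$, expanding the squares gives
$$Q=-4\Big\|q'+\frac W4\Big\|^2-4D^2+4\int\Big(\Phi(w)-\frac{w^2}2\Big).$$
At $t=0$ the first term vanishes and $D=\|(w_0-q_0)'\|$, where
\begin{equation}\label{wq}
w_0-q_0=\frac{4\eps}\ell\chi'(\sigma/\ell)\sin(\sigma/2)-\frac{4\eps}{\ell^2}\chi''(\sigma/\ell)\cos(\sigma/2).
\end{equation}
Thus $D(0)^2\leq C\eps^2/\ell$. Next, $\Phi(w)-w^2/2=-w^3/3+w^4/4+O(w^5)$. Since $\cos^3$ has a bounded primitive, \eqref{wq} and an integration by parts give $\int w_0^3=O(\eps^3)$. For large $\ell$ we have $|w_0|\geq c\eps$ on a set of measure at least $c\ell$. Therefore, for small $\eps$,
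$$Q(0)\geq\eps^3\Big(c\,\eps\ell-C-\frac C{\eps\ell}\Big).$$
This is positive if $\eps\ell$ is large, and Proposition \ref{criterion} applies.
\end{proof}

The next lemma shows that a small packet can accumulate a large amount of $Q$ before it collides. Its proof uses the usual bootstrap for nonlinear instability, as in \cite{GS}.

\begin{lemma}\label{lem-packet}
Let $\delta\in(0,1)$. There is $c_\delta>0$ such that, for every large enough $\tau$, some datum of the form \eqref{packet} satisfies
$$\|z_0\|_{H^m}\leq C(m)\delta,\qquad T>\tau,\qquad Q(\tau)\geq c_\delta e^{\tau/2},\qquad J(\tau)\leq Ce^{\tau/4}.$$
\end{lemma}

\begin{proof}
Take $\eps=\eta e^{-\tau/4}$ and $\ell=\delta^2\eps^{-2}$, where $\eta>0$ is a small constant depending only on $\chi$. Then $\|z_0\|_{H^m}\leq C(m)\delta$. As $\tau\to\infty$ we have $\eps\ell\to\infty$, so $Q(0)>0$.

On real functions $\|\cdot\|_A$ is an algebra norm that dominates the $L^\infty$ norm. So $y(t)=\|z(t)\|_A$ satisfies $y(0)\leq C\eps$ and, as long as $y\leq1/2$,
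$$y(t)\leq e^{t/4}y(0)+\int_0^te^{(t-s)/4}y(s)^2\,ds.$$
For small $\eta$, a continuity argument and \eqref{alternative} give $T>\tau$ and $y(t)\leq2y(0)e^{t/4}$ on $[0,\tau]$. In particular $\int_0^\tau y\leq C$. Since $\|N(z)'\|\leq Cy\|z'\|$, Gronwall's lemma yields $\|z'(t)\|\leq Ce^{t/4}$ on $[0,\tau]$. The bound on $J(\tau)$ follows.

Next, $Lz_0-z_0/4=i(\partial_\sigma^2+1/4)(w_0-q_0)$ has Wiener norm $O(\eps/\ell)$, by \eqref{wq}. Duhamel's formula then gives
$$\|z(t)-e^{t/4}z_0\|_A\leq C\eps e^{t/4}(\eta+\tau/\ell),\qquad 0\leq t\leq\tau.$$
If $\eta$ is small and $\tau$ is large, it follows that for $t\in[\tau-1,\tau]$ we have $c\eta\leq|w(t)|\leq1/2$ on a set of measure at least $c\ell$. For such $t$,
$$M(t)\geq c\eta^4\ell=c\eta^2\delta^2e^{\tau/2}.$$
Since $\rho=0$, \eqref{identity} gives $\dot Q\geq\frac34Q+M$. As $Q(0)>0$, we conclude that $Q(\tau)\geq\int_{\tau-1}^\tau M\geq c_\delta e^{\tau/2}$.
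\end{proof}

\subsection{Density and contact}

\begin{proof}[Proof of Theorem \ref{thm-generic} (i)]
We show that every nonempty open set $\mathcal V\subset X^m$ meets the interior of $\{T<\infty\}$. This is clear if $T$ is finite on all of $\mathcal V$. Otherwise let $z_1$ be a global solution with $z_1(0)\in\mathcal V$, decomposed with $\gamma<1/(16C_1)$. The associated quantities carry the index $1$.

By Proposition \ref{criterion} we have $Q_1\leq J_1/2$ at all times. Then \eqref{Jdot} gives $\dot J_1\leq(J_1+1)/4$, so $J_1(t)\leq Ce^{t/4}$. Furthermore $e^{-t/2}G_1$ is the derivative of the nonnegative function $e^{-t/2}I_1$, and therefore
$$\limsup_{t\to\infty}e^{-t/2}Q_1(t)\geq0.$$
Fix $\delta$ so that $\mathcal V$ contains the closed ball of radius $C(m)\delta$ around $z_1(0)$. By the above and Lemma \ref{lem-packet}, there are a time $\tau$ and a packet solution $z_2$ on $[0,\tau]$, with $\|z_2(0)\|_{H^m}\le C(m)\delta$, such that
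\begin{equation}\label{sum}
Q_1(\tau)+Q_2(\tau)>J_1(\tau)+J_2(\tau).
\end{equation}

We now place the packet far away, keeping $\tau$ fixed. Let $z_2^h=z_2(t,\sigma-h)$, and let $z$ be the solution with datum $z_1(0)+z_2^h(0)\in\mathcal V$. We decompose it with $g=g_1$ and $W_0=W_1(0)+W_2^h(0)$. The trajectories of $z_1$ and $z_2$ over $[0,\tau]$ are compact in $X^1$. Hence, as $h\to\infty$, the function $1+w_1+w_2^h$ stays bounded away from zero, and $w_1w_2^h\to0$ in $C([0,\tau],H^1)$. The sum $z_1+z_2^h$ solves \eqref{eqz} up to the error
$$\frac{w_1w_2^h\,(2+w_1+w_2^h)}{2(1+w_1)(1+w_2^h)(1+w_1+w_2^h)},$$
which tends to zero in the same space. By Gronwall's lemma, $z$ exists on $[0,\tau]$ for large $h$, and $z-z_1-z_2^h\to0$ in $C([0,\tau],H^1)$.

Consequently $E$, $I(\tau)$ and $\dot I(\tau)$ converge to the sums of the corresponding quantities for $z_1$ and $z_2$. By \eqref{sum} we have $Q(\tau)>J(\tau)$ for large $h$. Proposition \ref{criterion} shows that $z(0)$ is interior to $\{T<\infty\}$.
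\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-generic} (ii)]
Take a decomposition with $\gamma<1/(16C_1)$ and set $\Lambda=e+M$. For $w\geq-1/2$ we have $\Phi(w)\leq Cw^2$. For $w<-1/2$ we have
$$\Phi(w)\leq\log\Lambda+\frac1{\Lambda(1+w)}\leq4w^2\log\Lambda+C\frac{R(w)}\Lambda.$$
Hence $\|z'\|^2\leq E+C\|w\|^2\log\Lambda+C$. In view of \eqref{interp}, there is an absolute constant $C_2$ such that
\begin{equation}\label{loglog}
|\dot J|\leq\|z'\|\leq C_2J\log\Lambda.
\end{equation}

Fix $t_0\in[0,T)$ with $4C_2(T-t_0)\leq1$, and let $S(t)=\max_{[t_0,t]}J$. From now on $C$ may depend on $z$ and $t_0$. By \eqref{virial} and \eqref{absorb} we have $\ddot I\geq M/2-J^2$. Two integrations give
\begin{equation}\label{twice}
\int_{t_0}^t(t-s)\Lambda(s)\,ds\leq CS(t)^2.
\end{equation}
Applying $\log x\leq x$ to $x=(t-s)\Lambda(s)/S(t)^2$, we find
$$\int_{t_0}^t\log\Lambda\leq2(T-t_0)\log S(t)+C.$$
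Then \eqref{loglog} implies $\log S(t)\leq C+\frac12\log S(t)$, so $S$ is bounded. By \eqref{twice} the function $(T-s)\Lambda(s)$ is integrable, and thus $\log\Lambda\in L^8(t_0,T)$. From \eqref{loglog}, \eqref{interp} and \eqref{eqz} we obtain
$$w\in L^8((t_0,T),H^1),\qquad \partial_tw\in L^8((t_0,T),H^{-1}).$$

Let $w=\sum w_n$, $n=1,2,4,\dots$, be the Littlewood--Paley decomposition. Given $t\in[t_0,T)$, compare $w_n(t)$ with its average over a subinterval of length $(T-t_0)n^{-2}$ containing $t$. This gives $\|w_n(t)\|\leq Cn^{-3/4}$, hence $\|w_n(t)\|_{L^\infty}\leq Cn^{-1/4}$. Each $w_n(t)$ has a limit in $H^1$ as $t\to T$. So $w(t)$ converges uniformly to a continuous function that tends to $0$ at infinity. By \eqref{alternative} this function takes the value $-1$.
\end{proof}

\section{Self-similar collisions of smooth filament pairs}\label{sect-selfsim}

The function $\sqrt t\,u(\sigma/\sqrt t)$ solves \eqref{eqpsi} for $t>0$ when
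\begin{equation}\label{equ}
i(u-xu')+2u''=\frac1{\Re u},\qquad \Re u>0.
\end{equation}
After time reversal it describes a collision at the origin. The variable $x$ of \cite[Theorem 3.1]{BFM} differs from ours by a factor $\sqrt2$, which only rescales $\alpha$.

\subsection{Profiles of arbitrary slope}

\begin{theorem}\label{thm-slopes}
\leavevmode
\begin{enumerate}
\item[(i)] For any Cauchy data at $x=0$ with $\Re u(0)>0$, the solution of \eqref{equ} exists on $[0,\infty)$ and satisfies $u(x)=\alpha x+O(1)$ with $\Re\alpha>0$. The slope $\alpha$ depends continuously on the data.
\item[(ii)] For every $\theta>0$ there is an even, real-analytic solution of \eqref{equ} on $\R$ with $u(x)=\alpha|x|+O(1)$ and $\Re\alpha=\theta$.
\item[(iii)] There is $K_*>0$ such that a solution on $[0,\infty)$ with $u(0)=1$ and $u(x)\sim\alpha x$ exists if and only if $\Re\alpha\geq K_*$. If $\Re\alpha>K_*$ there are at least two.
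\end{enumerate}
\end{theorem}

\begin{remark}
Adding $i\beta x$ with $\beta\in\R$ preserves \eqref{equ}. So if a corner is allowed, as in \cite{BFM}, and $u(0)$ is left free, the slopes that occur are exactly those with $\Re\alpha>0$. Statement (iii) describes the slopes under the normalization of \cite{BFM}.
\end{remark}

\begin{proof}
Set $a=\Re u$, $y=a/x$ and $v=u-xu'=v_1+iv_2$. Equation \eqref{equ} gives $v_1=-2\Im u''$ and
\begin{equation}\label{ode}
\begin{gathered}
\Big(\frac ux\Big)'=-\frac v{x^2},\qquad \big(e^{-ix^2/4}v\big)'=-\frac{e^{-ix^2/4}}{2y},\\
\big(e^{-ix^2/4}u''\big)'=-\frac{a'}{2a^2}\,e^{-ix^2/4}.
\end{gathered}
\end{equation}

(i) The function $\mathcal E=|v|^2/x^2-\log y$ satisfies $\mathcal E'=-2|v|^2/x^3\leq0$. Hence
\begin{equation}\label{lower}
y(x)\geq e^{-\mathcal E(x_0)},\qquad x\geq x_0>0.
\end{equation}
By \eqref{ode}, $v$ grows at most linearly, so the solution is global. Since $xa'=a+2\Im u''$, we have $|a'|/a^2\leq Cx^{-2}(1+|u''|)$ for $x\geq1$. The last equation in \eqref{ode} and Gronwall's lemma show that $u''$ is bounded. By \eqref{equ} so is $v$, and the bounds are locally uniform in the data. The first equation in \eqref{ode} now gives the limit $\alpha$ of $u/x$, its continuity, and
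\begin{equation}\label{slope}
|u(x)-\alpha x|\leq\sup|v|,\qquad |a(x)-x\Re\alpha|\leq\sup|v_1|.
\end{equation}
By \eqref{lower}, $\Re\alpha>0$.

(ii) For $\eps>0$ take $u(0)=\eps-i/\eps$ and $u'(0)=0$. The solution is even and analytic, and $u''(0)=-i\eps/2$. From $4a'''=-2a'/a^2+x(a-xa')$ we see that the first three derivatives of $a$ vanish at $0$, while $a^{(4)}(0)=\eps/4$. So $a'>0$ for small $x>0$. By \eqref{ode}, the function
$$Z=|u''|^2+\frac12\Big(\frac{a'}a\Big)^2\quad\text{satisfies}\quad Z'=-\Big(\frac{a'}a\Big)^3,\quad Z(0)=\frac{\eps^2}4.$$
At a first positive zero of $a'$ we would have both $Z<\eps^2/4$ and $Z\geq v_1^2/4=a^2/4>\eps^2/4$. Hence $a'>0$ on $(0,\infty)$ and $Z\leq\eps^2/4$. In particular $|v_1|\leq\eps$ and $a(x)\leq\eps e^{\eps x}$. Taking $x=1/\eps$ in \eqref{slope} we get $\Re\alpha\leq4\eps^2$.

Since $a$ is increasing, \eqref{ode} also gives $|u''-u''(0)e^{ix^2/4}|\leq1/(2\eps)$. Thus $a''\geq\frac\eps2\sin(x^2/4)-\frac1{2\eps}$, and \eqref{slope} at $x=1$ yields
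$$\Re\alpha\geq a(1)-\eps\geq c\eps-\frac1{4\eps}.$$
By continuity, $\Re\alpha$ takes every positive value as $\eps$ runs through $(0,\infty)$.

(iii) Adding $i\beta x$, we may assume that $u'(0)=p$ is real. By (i), $\theta(p)=\Re\alpha$ is continuous and positive on $\R$. It suffices to show that $\theta(p)\to\infty$ as $P=|p|\to\infty$, and to take $K_*=\min\theta$.

Let $A(X)=a(X/P)$ and $V(X)=v_2(X/P)$. Then $A(0)=1$, $A'(0)=\pm1$, $V(0)=0$, and
$$2P^2A''=\frac1A+V,\qquad 2P^2V'=X(A-XA').$$
On $[0,3]$, as long as $|A'|\leq2$, we have $A\leq7$ and $V=O(P^{-2})$. Hence $A''>0$ and
$$(A')^2=1+P^{-2}\log A+O(P^{-4})\leq1+o(1),$$
so these properties hold on all of $[0,3]$.

If $p>0$ then $A'\to1$. Suppose that $p<0$ and fix $\eta\in(0,1/2)$. On the interval where $|A'|\leq1-\eta$ we have $A\leq e^{-\eta P^2/2}$. There $A''$ tends to infinity uniformly, so the length of this interval tends to $0$. The interval begins before $X=1/(1-\eta)$ because $A>0$, and after $X=1-o(1)$ because $|A'|\leq1+o(1)$. As $\eta$ is arbitrary, $A'(X)\to\operatorname{sgn}(X-1)$ for $X\neq1$.

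In both cases, at $x_1=3/P$ we obtain $|v(x_1)|\to1$ and $y(x_1)\geq(2/3-o(1))P$. On $[x_1,1]$, as long as $y\geq P/6$, \eqref{ode} gives $|v|\leq1+o(1)$ and
$$y\geq y(x_1)-\frac{1+o(1)}{x_1}\geq\Big(\frac13-o(1)\Big)P.$$
So these bounds hold up to $x=1$. Then \eqref{lower} with $x_0=1$ gives $\theta(p)\geq e^{-2}P/6$ for large $P$.
\end{proof}

\subsection{A profile without oscillations}

By \eqref{ode}, $e^{-ix^2/4}u''$ has a limit at infinity. Unless this limit is zero, the curvature of the profile is not square integrable. We now construct a profile for which it is zero.

\begin{theorem}\label{thm-profile}
There are $\alpha_*\in\C$ with $\Re\alpha_*>0$ and an even, real-analytic solution $u_*$ of \eqref{equ} on $\R$ such that, as $|x|\to\infty$,
\begin{equation}\label{symbol}
u_*(x)=\alpha_*|x|+O(|x|^{-1}),\qquad u_*^{(j)}(x)=O(|x|^{-1-j})\quad\text{for all }j\geq2.
\end{equation}
\end{theorem}

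\begin{remark}
Huang, Qin, Wang and Wei \cite{HQWW} found self-similar profiles for another fluid model by applying Schauder's theorem to a set defined by monotonicity and convexity. We follow this general idea, with complete monotonicity in $x^2$. We use the following classical fact \cite[Chapters 1 and 3]{SSV}. If $A>0$ is smooth on $(0,\infty)$ and $(-1)^nA^{(n+1)}\geq0$ for all $n\geq0$, then $1/A$ is the Laplace transform of a unique positive measure on $[0,\infty)$.
\end{remark}

\begin{proof}
Let
$$h(r)=e^{-r}+2\sqrt r\int_0^{\sqrt r}e^{-s^2}ds,\qquad\text{so that}\quad h'(r)=\int_0^1e^{-rs^2}ds.$$
Then $h(0)=h'(0)=1$, $h''(0)=-1/3$, $h(r)\leq1+\sqrt{\pi r}$, and $h(r)\to\infty$ as $r\to\infty$. Since $h-2rh'=e^{-r}$, the function $h_\lambda(x)=h(\lambda x^2/4)$ satisfies
$$h_\lambda-xh_\lambda'=e^{-\lambda x^2/4},\qquad 2h_\lambda''=\lambda e^{-\lambda x^2/4}.$$
We look for
\begin{equation}\label{ansatz}
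u_*(x)=\int\frac{h_\lambda(x)}{\lambda+i}\,d\mu_*(\lambda),
\end{equation}
with $\mu_*$ a finite positive measure on $(0,\infty)$ having a finite second moment. This function solves \eqref{equ} provided that
\begin{equation}\label{product}
\int e^{-\lambda r}d\mu_*(\lambda)\cdot\int\frac{\lambda\,h(\lambda r)}{1+\lambda^2}\,d\mu_*(\lambda)=1,\qquad r\geq0.
\end{equation}

Before solving \eqref{product}, let us check that it implies the theorem. The solution $u_*$ is even, and it is analytic because it solves \eqref{equ}. By Theorem \ref{thm-slopes} (i) it has a slope $\alpha_*$ with $\Re\alpha_*>0$. Therefore
$$\int e^{-\lambda x^2/4}d\mu_*=\frac1{\Re u_*(x)}\leq\frac C{|x|}.$$
This bounds $|u_*-xu_*'|$, so the first equation in \eqref{ode} gives the first estimate in \eqref{symbol}. The others follow from $|h_\lambda^{(j)}(x)|\leq C_j|x|^{-j}e^{-\lambda x^2/16}$, valid for $j\geq2$.

\medskip

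We solve \eqref{product} by a fixed point argument on the set $\mathcal K$ of probability measures $\nu$ on $[0,\infty)$ such that
$$\int\lambda\,d\nu=1,\qquad\int\lambda^2d\nu\leq3.$$
This set is nonempty, convex, and compact for narrow convergence. For $\nu\in\mathcal K$ let $A_\nu(r)=\int h(\lambda r)\,d\nu(\lambda)$. By the fact recalled above,
$$\frac1{A_\nu(r)}=\int e^{-\lambda r}d\mu_\nu(\lambda)$$
for a probability measure $\mu_\nu$. Differentiating at $r=0^+$ we get
\begin{equation}\label{moments}
\int\lambda\,d\mu_\nu=1,\qquad\int\lambda^2d\mu_\nu=2+\frac13\int\lambda^2d\nu\in[2,3].
\end{equation}
Since $A_\nu\to\infty$, we have $\mu_\nu(\{0\})=0$. Since $A_\nu\leq1+\sqrt{\pi r}$, we have $\int\lambda^{-1}d\mu_\nu=\int_0^\infty dr/A_\nu=\infty$.

For $c>0$ set
$$m_c(\lambda)=\frac\lambda{1+c^2\lambda^2},\qquad \phi_\nu(c)=(1+c^2)\int(\lambda-1)\,m_c(\lambda)\,d\mu_\nu.$$
The ratio $(1+c^2)/(1+c^2\lambda^2)$ decreases in $c$ if $\lambda>1$ and increases if $\lambda<1$. As $\mu_\nu\neq\delta_1$, the continuous function $\phi_\nu$ is strictly decreasing. Its limit at $0$ is $\int\lambda^2d\mu_\nu-1>0$, and its limit at infinity is $\int(1-\lambda^{-1})\,d\mu_\nu=-\infty$. So it has a unique zero $c=c_\nu$. We define
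$$\mathcal P(\nu)=p\,\mu_\nu,\qquad p=\frac{m_{c}}{\int m_{c}\,d\mu_\nu}.$$

We first show that $\mathcal P(\mathcal K)\subset\mathcal K$. By the choice of $c$, the probability measure $\mathcal P(\nu)$ has mean $1$. The function $m_c$ increases and then decreases, and it vanishes at $0$ and at infinity. So $\{p\geq1\}$ is an interval $[\lambda_1,\lambda_2]$, and
$$(\lambda-\lambda_1)(\lambda-\lambda_2)(p(\lambda)-1)\leq0\qquad\text{for all }\lambda\geq0.$$
We integrate this against $\mu_\nu$. As $p\,\mu_\nu$ and $\mu_\nu$ have the same mass and the same mean, \eqref{moments} yields $\int\lambda^2p\,d\mu_\nu\leq\int\lambda^2d\mu_\nu\leq3$.

We next show that $\mathcal P$ is continuous. If $\nu_n\to\nu$ in $\mathcal K$, then $A_{\nu_n}\to A_\nu$ pointwise, by the moment bounds. Hence $\mu_{\nu_n}\to\mu_\nu$ narrowly, by the continuity theorem for Laplace transforms. For each $c>0$ the integrand of $\phi_\nu(c)$ is bounded and continuous, so $\phi_{\nu_n}\to\phi_\nu$ pointwise. Strict monotonicity gives $c_{\nu_n}\to c_\nu$. Then $m_{c_{\nu_n}}\to m_{c_\nu}$ uniformly, and $\mathcal P(\nu_n)\to\mathcal P(\nu)$.

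By the Schauder--Tychonoff theorem, $\mathcal P$ has a fixed point $\nu$. Let $c=c_\nu$, let $\mu$ be the image of $\mu_\nu$ under $\lambda\mapsto c\lambda$, and let $\beta=\int m_1\,d\mu$. The image of $\nu$ under the same map is $\beta^{-1}m_1\mu$. Hence
$$\int e^{-\lambda r}d\mu=\frac1{A_\nu(cr)},\qquad\int h(\lambda r)\,m_1(\lambda)\,d\mu=\beta A_\nu(cr),$$
and $\mu_*=\beta^{-1/2}\mu$ solves \eqref{product}.
\end{proof}

\subsection{Filaments that are parallel at infinity}

We finally show that $u_*$ describes the collision of smooth perturbations of the straight pair. Away from the collision point, the final shape of the filaments can be prescribed.

\begin{theorem}\label{thm-local}
Let $\varphi:\R\to\C$ be equal to $\alpha_*|\sigma|$ near $0$ and to $1$ outside a compact set. Assume that on $\R^*$ it is smooth and $\Re\varphi>0$. Then there is $z_0\in\bigcap_mX^m$ with $T=T(z_0)<\infty$ such that $\psi(t)\to\overline\varphi-iT/2$ uniformly as $t\to T$. Moreover, in a fixed neighbourhood of $\sigma=0$ and for every $n$,
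$$\psi(t,\sigma)=-\frac{iT}2+\sqrt{T-t}\;\overline{u_*}\Big(\frac\sigma{\sqrt{T-t}}\Big)+O\big((T-t)^n\big),$$
and all the $\sigma$-derivatives of the remainder are also $O((T-t)^n)$.
\end{theorem}

\begin{remark}
As in \cite{BFM2}, we solve the equation starting from the collision time. There the contraction comes from the largeness of $\alpha$. Here it comes from an error that vanishes to high order, a device used by Bourgain and Wang \cite{BW}.
\end{remark}

\begin{proof}
Let $H(t,\sigma)=\sqrt t\,u_*(\sigma/\sqrt t)$. By \eqref{symbol}, $H(t)\to\alpha_*|\sigma|$ in $C^\infty(\R^*)$ as $t\to0$. Since $H$ solves \eqref{eqpsi}, it is smooth on $[0,\infty)\times\R^*$.

On $\R^*$, equation \eqref{eqpsi} and the value $\varphi$ at $t=0$ determine a formal Taylor series in $t$, by formulas that are local in $\sigma$. For small $|\sigma|$ this is the series of $H$, and for large $|\sigma|$ it is $1-it/2$. Borel's lemma and a partition of unity in $\sigma$ provide a function $\psi_a$ with this Taylor series, which is smooth on $[0,\infty)\times\R^*$, equals $H$ near $\sigma=0$, and equals $1-it/2$ for large $|\sigma|$. For small $t>0$ it satisfies
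\begin{equation}\label{bounds}
\Re\psi_a\geq c\sqrt t,\qquad|\partial_\sigma^j\psi_a|\leq C_jt^{(1-j)/2}\quad(j\geq1).
\end{equation}
The error $f=i\partial_t\psi_a+\partial_\sigma^2\psi_a-1/(2\Re\psi_a)$ is supported in a fixed compact subset of $\R^*$ and is flat at $t=0$. So $\|f(t)\|_{H^m}=O(t^n)$ for all $m$ and $n$.

We look for a solution $\psi_a+\zeta$ of \eqref{eqpsi}, with
\begin{equation}\label{duhamel}
\zeta(t)=-i\int_0^te^{i(t-s)\partial_\sigma^2}\big(F(\zeta)-f\big)(s)\,ds,
\end{equation}
where
$$F(\zeta)=\frac1{2\Re(\psi_a+\zeta)}-\frac1{2\Re\psi_a}.$$
For $m\geq1$ we use the norms
$$\|\zeta\|_{m,t}=\sum_{j=0}^mt^{(j-m)/2}\|\partial_\sigma^j\zeta\|_{L^2}.$$
They are invariant under the linear Schr\"odinger flow and nonincreasing in $t$. If $\zeta(\sigma)=\sqrt t\,Z(\sigma/\sqrt t)$, then $\|\zeta\|_{m,t}=t^{3/4-m/2}\|Z\|_{m,1}$. In the variable $x=\sigma/\sqrt t$ we have
$$F(\zeta)=\frac b{2\sqrt t}\Big(\frac1{1+b\,\Re Z}-1\Big),\qquad b(x)=\frac{\sqrt t}{\Re\psi_a(t,\sqrt t\,x)}.$$
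By \eqref{bounds}, $b$ is bounded in $W^{m,\infty}$ uniformly in $t$. If $\|\zeta\|_{m,t}\leq t$ and $t$ is small, then $Z$ is small in the algebra $H^m$. For such functions we obtain $\Re(\psi_a+\zeta)\geq\frac12\Re\psi_a$ and
$$\|F(\zeta_1)-F(\zeta_2)\|_{m,t}\leq\frac{B_m}t\|\zeta_1-\zeta_2\|_{m,t},$$
with constants $1\leq B_1\leq B_2\leq\cdots$.

Let $n\geq2B_m$, so that $\int_0^tB_ms^{n-1}ds\leq t^n/2$. If $t_{m,n}\leq1$ is small enough, the right-hand side of \eqref{duhamel} defines a contraction on the set
$$\big\{\zeta\in C((0,t_{m,n}],H^m):\ \|\zeta(t)\|_{m,t}\leq t^n\big\}$$
for the norm $\sup_tt^{-n}\|\zeta(t)\|_{m,t}$.

Let $\zeta$ be the fixed point for $m=1$ and $n=2B_1$, defined on an interval $(0,T]$. Since $\|\cdot\|_{1,t}\leq\|\cdot\|_{m,t}$ for $t\leq1$, uniqueness shows that each of the other fixed points coincides with $\zeta$ for small $t$. Hence $\|\zeta(t)\|_{H^m}=O(t^n)$ as $t\to0$, for all $m$ and $n$. By persistence of regularity, $\zeta(t)$ belongs to every $H^m$ on all of $(0,T]$. The function
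$$\psi(t)=\overline{(\psi_a+\zeta)(T-t)}-\frac{iT}2,\qquad0\leq t<T,$$
has all the stated properties.
\end{proof}

\end{document}
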